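\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Fixing Coordinates in Bulk\\
A $2^{\widetilde O(n^{2/3})}$ Algorithm for Unique Sink Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{unique sink orientation} directs the edges of the $n$-dimensional cube so that every face has exactly one sink. Finding the sink of the whole cube generalises linear programming and the P-matrix linear complementarity problem. Subexponential algorithms for acyclic orientations have long been available, but for general orientations the best published bound, from 2001, is $O(1.438^n)$ expected vertex evaluations.

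We give a randomised algorithm that finds the sink of every unique sink orientation in expected time $2^{O(n^{2/3}\log^3 n)}$. It applies three rules to a family of faces built around a random set of coordinates. A counting argument shows that the random set is unlikely to produce a configuration on which all three rules fail. As a consequence, linear complementarity problems with an $n\times n$ P-matrix can be solved with $2^{O(n^{2/3}\log^3 n)}$ expected arithmetic operations. We also extend the algorithm to grids.
\end{abstract}

\noindent\textbf{Keywords:} exact algorithms, subexponential time algorithms, randomised algorithms, unique sink orientations, linear complementarity.

\section{Introduction}

Orientations of cubes have served as a model for pivoting algorithms for almost fifty years. In 1978, Stickney and Watson \cite{SW78} showed that a linear complementarity problem with a P-matrix (\textsc{P-LCP}) gives an orientation of a cube in which every face has a unique sink, and that the sink of the whole cube gives the solution. Szab\'o and Welzl \cite{SW01} called these \emph{unique sink orientations} (USOs) and asked how many vertices one must inspect to find the sink. General linear programs reduce to this problem as well \cite{GS06}, and it appears in the problem list of Kaibel and Pfetsch \cite{KP03}.

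An important special case is that of acyclic orientations. Here the \emph{Random-Facet} algorithm of Kalai \cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl \cite{MSW96} inspects at most $e^{2\sqrt n}$ vertices in expectation \cite{Gar02}. Hansen and Zwick \cite{HZ26} recently improved this bound to $e^{\sqrt{(2+o(1))n}}$. These analyses rank the facets by a topological order of the vertices. In general no such order exists: already \textsc{P-LCP} produces highly cyclic orientations \cite{Mor02}.

There has also been recent progress on lower bounds. The deterministic bound $\Omega(n^2/\log n)$ of Schurr and Szab\'o \cite{SS04} was raised to $\Omega(n^3/\log n)$ by Batziou et al.~\cite{BFHS26}. Balig\'acs, Disser and Mosis \cite{BDM26} proved that even randomised algorithms need $n^{\Omega(\log n)}$ evaluations. This rules out polynomial algorithms, and leaves the question whether general USOs require exponential time.

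In this paper, we show that they do not: the sink can be found in expected time $2^{O(n^{2/3}\log^3 n)}$. Our algorithm fixes a random set of coordinates to zero and then releases them, considering every set of released coordinates. There are $2^{O(s\log n)}$ ways to release $s$ coordinates. To pay for this enumeration, we make sure that every recursive call fixes roughly $s\,n^{1/3}$ coordinates. Their values are read from the sinks of facets, which we obtain in one of two ways. If many facet sinks are zero on many of the released coordinates, then they have been computed at an earlier stage. If not, then many facet sinks resemble each other, and we can guess large parts of them.

Two ingredients of the analysis are borrowed. Comparing a random sample with the elements outside it is familiar from Clarkson's linear programming algorithm \cite{Cla95}. Counting sets by means of small fingerprints goes back to Kleitman and Winston \cite{KW82} and underlies the container method \cite{BMS15,ST15}. We prove what we need of both directly.

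For general USOs, the best published upper bounds are still those in the paper of Szab\'o and Welzl \cite{SW01}; see the overviews in \cite{BDM26,BFHS26,HZ26}. Their deterministic algorithm uses $O(1.61^n)$ vertex evaluations. Their randomised algorithm, combined with Rote's optimal strategy for dimension three, uses $O(1.438^n)$ evaluations in expectation.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ denotes the binary logarithm. The \emph{$n$-cube} has vertex set $\{0,1\}^n$. Two vertices that differ only in coordinate $j$ are joined by an edge in \emph{direction} $j$.

A \emph{face} $z$ is an assignment of values in $\{0,1\}$ to some of the coordinates. We identify it with the set of vertices that agree with it. The unassigned coordinates are \emph{free}, and $U(z)$ is the set of free coordinates. For $j\in U(z)$ and $c\in\{0,1\}$, the \emph{facet} $z[j\leftarrow c]$ is obtained by also assigning $c$ to $j$.

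An orientation of the edges is a \emph{unique sink orientation} if every face $z$ contains exactly one vertex that has no outgoing edge inside $z$. This vertex is the \emph{sink} $\sigma(z)$. The restriction of a USO to a face $z$ is a USO of dimension $|U(z)|$. The orientation is accessed by \emph{vertex evaluations}, each of which returns the orientations of all edges at one vertex. In the \textsc{Sink Finding} problem we are given a USO in this way and must find the sink of the whole cube.

We use only two properties of USOs, both of them standard.

\begin{lemma}\label{lem:basic}
Let $z$ be a face of a USO.
\begin{enumerate}
\item[(a)] If $z'\subseteq z$ is a face and $\sigma(z)\in z'$, then $\sigma(z')=\sigma(z)$.
\item[(b)] Let $j\in U(z)$ and $c\in\{0,1\}$. Then $\sigma(z)_j=c$ if and only if the edge in direction $j$ at $\sigma(z[j\leftarrow c])$ is incoming.
\end{enumerate}
\end{lemma}

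\begin{proof}
A vertex without outgoing edges in $z$ has none in $z'$, which gives (a). If the edge in (b) is incoming, then the sink of the facet is the sink of $z$. The converse follows from (a).
\end{proof}

We count a vertex evaluation as one step. A recursive call treats its face as a cube of its own. Translating its evaluations back to the input cube multiplies the total running time by a polynomial, which does not affect our bounds.

\section{A Subexponential Algorithm for Sink Finding}\label{sec:alg}

This section describes the algorithm and bounds its running time. The algorithm works in rounds, and the bound relies on the fact that a round succeeds with probability at least $1/2$. We prove this fact in Section~\ref{sec:suffice}.

\subsection{The Algorithm}

On a cube of dimension $n$ we use the parameters
\[
\ell=\lceil\log n\rceil+3,\qquad
h=\Big\lceil \frac{n^{1/3}}{\ell^2}\Big\rceil,\qquad
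g=\Big\lfloor \frac{n}{2048\,h}\Big\rfloor,\qquad
r=h\ell^4,\qquad
s_0=h\ell^5 .
\]
Note that $2^\ell\ge 8n$. Since $g=\Theta(n^{2/3}\ell^2)$ and $hs_0=\Theta(n^{2/3}\ell)$, there is a constant $n_0\ge2$ such that
\begin{equation}\label{eq:large}
g\ge 2hs_0\qquad\text{for all } n\ge n_0 .
\end{equation}
Cubes of dimension below $n_0$ are solved by evaluating all vertices.

A round starts by drawing a uniformly random set $P\subseteq[n]$ of size $g$. A \emph{state} is a pair $(B,\alpha)$, where $B\subseteq P$ and $\alpha$ assigns values to at most $r$ coordinates outside $P$. We write $|\alpha|$ for the number of coordinates that $\alpha$ assigns. The \emph{level} of the state is $|B|$. Its face $z(B,\alpha)$ consists of $\alpha$ together with the value $0$ on every coordinate of $P\setminus B$. Thus $B$ is the released part of $P$, and $z(P,\emptyset)$ is the whole cube.

During the round we keep a \emph{pool} of evaluated vertices. To \emph{call} a face means to find its sink recursively, evaluate this vertex in the current cube, and add it to the pool. A face is \emph{solved} if its sink is in the pool. By scanning the pool we can test whether a face is solved and, if so, retrieve its sink.

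States are processed in order of increasing level. For a state $(B,\alpha)$ of level $s$ with face $z$, we have the following rules.

\begin{enumerate}
\item \emph{Base rule}, for $s\le s_0$. Call $z$.

\item \emph{Guessing rule}, for $s>s_0$. Consider every nonempty $F\subseteq B$ such that the facets $z[i\leftarrow0]$, $i\in F$, are all solved. Let $R$ be the set of coordinates in $U(z)$ on which the sinks of these facets all agree, and let $\mu$ be their common assignment on $R$. Form $\lfloor |R|/(hs)\rfloor$ disjoint blocks of size $hs$ in $R$.

For every block $Q$, every assignment $\nu$ on $Q$ that differs from $\mu$ in at most $2s$ places, every $j\in U(z)$ and every $c\in\{0,1\}$, call the face obtained from $z$ by assigning $\nu$ to $Q$ and $c$ to $j$. Skip the call if these two assignments conflict.

\item \emph{Fixing rule}, for $s>s_0$. Let $J$ be the set of $j\in U(z)$ for which $z[j\leftarrow0]$ or $z[j\leftarrow1]$ is solved. If $|J|\ge hs$, compute $\sigma(z)_j$ for all $j\in J$ by Lemma~\ref{lem:basic}(b), add these values to $z$, and call the resulting face. By Lemma~\ref{lem:basic}(a), this solves $z$.
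\end{enumerate}

Algorithm~\ref{alg:main} puts the rules together. It only returns a vertex that it has evaluated and found to be the sink, so its answer is always correct.

\begin{algorithm}[ht]
\caption{\textsc{FindSink}, on a USO of dimension $n$}\label{alg:main}
\begin{algorithmic}
\IF{$n<n_0$}
  \STATE evaluate all vertices and return the sink
\ENDIF
\REPEAT
  \STATE empty the pool and draw a uniformly random $P\subseteq[n]$ with $|P|=g$
  \FOR{$s=0,1,\dots,g$}
    \FORALL{states $(B,\alpha)$ of level $s$}
      \IF{$s\le s_0$}
        \STATE apply the base rule
      \ELSE
        \STATE apply the guessing rule and then the fixing rule
      \ENDIF
    \ENDFOR
  \ENDFOR
\UNTIL{the pool contains a vertex without outgoing edges}
\RETURN this vertex
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:success}
On every USO of dimension $n\ge n_0$, a round finds the sink with probability at least $1/2$.
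\end{proposition}

\subsection{Running Time Analysis}\label{sec:time}

We first count the calls in one round. The set $[n]$ has at most $(n+1)^t\le2^{\ell t}$ subsets of size at most $t$. The number of assignments $\alpha$ is at most
\begin{equation}\label{eq:alpha}
(2n+1)^r\le 2^{\ell r}=2^{s_0}.
\end{equation}

The base rule therefore makes at most $2^{\ell s_0+s_0}\le2^{4\ell s_0}$ calls in total. Each of them fixes at least $g-s_0$ coordinates, and $g-s_0\ge hs_0$ by \eqref{eq:large}.

A level $s>s_0$ has at most $2^{\ell s+s}$ states. For one state, the guessing rule has at most $2^s$ choices for $F$, at most $n$ for $Q$, at most $2^{2\ell s}$ for $\nu$, and at most $2n$ for $(j,c)$. The fixing rule makes at most one call. So the number of calls at this level is at most
\[
2^{\ell s+s}\big(2n^2\,2^{s+2\ell s}+1\big)\le 2^{3\ell s+2s+2\ell}\le2^{4\ell s},
\]
where the last step uses $s,\ell\ge4$. Each of these calls fixes at least $hs$ coordinates.

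Next consider the work outside the recursive calls. The size of the pool and the number of pairs of a state and a set $F$ are both at most $L=(g+1)2^{4\ell g}$. This work therefore takes time $n^{O(1)}L^2$. We take $n_0$ large enough that this is at most $2^{9\ell g}$.

Let $T(n)$ be the largest expected running time over all USOs of dimension at most $n$. By Proposition~\ref{prop:success}, round $t$ is reached with probability at most $2^{1-t}$. The counts above hold for every round, whatever happened before it. Hence, for $n\ge n_0$, the expected time on a USO of dimension $n$ is at most
\begin{equation}\label{eq:rec}
2\Big(2^{9\ell g}+\sum_{s=s_0}^{g}2^{4\ell s}\,T(n-hs)\Big).
\end{equation}
The term with $s=s_0$ accounts for the base rule.

To solve this recurrence, we measure a cube of dimension $n$ by
\[
\Phi(n)=8\,n^{2/3}\big(\lceil\log n\rceil+3\big)^3,\qquad \Phi(0)=0 .
\]
This function is increasing. For $0\le k\le n$, concavity of $x^{2/3}$ and the inequality $h\ge n^{1/3}/\ell^2$ give
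\[
\Phi(n)-\Phi(n-k)\ \ge\ 8\ell^3\big(n^{2/3}-(n-k)^{2/3}\big)\ \ge\ \frac{16\,\ell^3k}{3\,n^{1/3}}\ \ge\ \frac{5\ell k}{h}.
\]
So fixing $hs$ coordinates reduces the measure by at least $5\ell s$. We also have $9\ell g\le n^{2/3}\ell^3\le\Phi(n)-2$.

Choose a constant $C\ge1$ such that $T(n)\le C\,2^{\Phi(n)}$ for all $n<n_0$. If this bound holds in all dimensions below some $n\ge n_0$, then \eqref{eq:rec} is at most
\[
2\Big(\tfrac14\,2^{\Phi(n)}+C\,2^{\Phi(n)}\sum_{s\ge s_0}2^{-\ell s}\Big)\le C\,2^{\Phi(n)} .
\]
By induction, $T(n)\le C\,2^{\Phi(n)}$ for all $n$.

\subsection{Results}

Together with the proof of Proposition~\ref{prop:success} in Section~\ref{sec:suffice}, this analysis establishes our main result.

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} finds the sink of every unique sink orientation of the $n$-cube in expected time $2^{O(n^{2/3}\log^3n)}$. \qed
\end{theorem}

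A \emph{P-matrix} is a square matrix whose principal minors are all positive. In \textsc{P-LCP} we are given an $n\times n$ P-matrix $M$ and a vector $q$, and we seek $x,y\ge0$ with $y=Mx+q$ and $x^{\mathsf T}y=0$. The reduction of Stickney and Watson \cite{SW78} produces a USO of the $n$-cube in which a vertex evaluation takes $O(n^3)$ arithmetic operations and whose sink yields the solution. Degenerate instances are handled by lexicographic perturbation \cite{CPS92,FGMS20}.

\begin{corollary}
\textsc{P-LCP} can be solved with $2^{O(n^{2/3}\log^3n)}$ expected arithmetic operations, independently of the size of the entries. \qed
\end{corollary}

A \emph{grid} of dimension $d$ is a Cartesian product of $d$ complete graphs. A subgrid is obtained by choosing a nonempty set of vertices in each factor. An orientation of a grid is a USO if every subgrid has a unique sink. These orientations model generalised linear complementarity problems with P-matrices \cite{GMR08}. If the factors have $N$ vertices in total, then the sink can be found with $O(dN+d^{O(d)})$ expected edge evaluations \cite{GMRS08}. We can apply Theorem~\ref{thm:main} to grids by passing to a coarser orientation, as is done for cubes in \cite{SW01} and for two-dimensional grids in \cite{BMNT16}.

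\begin{corollary}
Let $b,d\ge2$. The sink of a USO of a $d$-dimensional grid with at most $b$ vertices in each factor can be found in expected time $b^{O(d^{2/3}\log^3d)}$. For $b$ polynomial in $d$, this is $2^{O(d^{2/3}\log^4d)}$.
\end{corollary}

\begin{proof}
Split each of the $m\le d$ factors that have at least two vertices into two nearly equal parts. Every $v\in\{0,1\}^m$ then selects a subgrid $G_v$. Declare direction $j$ outgoing at $v$ if the sink of $G_v$ has an outgoing edge into the other part of factor $j$.

For a face $z$ of the $m$-cube, the subgrids $G_v$ with $v\in z$ partition a subgrid $G_z$. A vertex $v\in z$ has no outgoing direction in $U(z)$ if and only if $G_v$ contains the sink of $G_z$. So every face has exactly one such vertex. Applied to one-dimensional faces, this shows that the two ends of each edge agree on its orientation. Hence we have defined a USO of the $m$-cube, and its sink identifies the sink of the grid.

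We run Algorithm~\ref{alg:main} on this cube, and answer each evaluation by recursively solving a grid with at most $\lceil b/2\rceil$ vertices per factor. The answers are always correct, so the sequence of evaluations does not depend on the random choices made in answering them. Each of the at most $\lceil\log b\rceil$ levels of recursion thus multiplies the expected time by $2^{O(d^{2/3}\log^3d)}$.
\end{proof}

\section{Why Three Rules Suffice}\label{sec:suffice}

We now prove Proposition~\ref{prop:success}. We first isolate the one configuration on which the rules can fail. We then show that each face has few such configurations, and that a random $P$ is likely to avoid all of them.

\subsection{A Single Step: Solving a State from Lower Levels}

Fix a face $z$ and let $a=\sigma(z)$. For $j\in U(z)$, let
\[
w^j=\sigma\big(z[j\leftarrow1-a_j]\big),\qquad D_j=\{k\in U(z): w^j_k\ne a_k\}.
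\]
So $w^j$ is the sink that results when coordinate $j$ is given the wrong value, and $D_j$ is the set of coordinates that change. Note that $j\in D_j$. For $A\subseteq U(z)$ and a real number $\delta$, let
\[
H(A,\delta)=\{j\in U(z): |D_j\cap A|\ge\delta\}.
\]
For nonempty $F\subseteq U(z)$ we define two more sets.
\begin{itemize}
\item $R(F)$ is the set of coordinates in $U(z)$ on which all $w^i$, $i\in F$, agree.
\item $N(F)$ is the set of $j\in U(z)$ such that $w^j$ differs from these common values on at most $|R(F)|/h$ coordinates of $R(F)$.
\end{itemize}
All these objects depend on $z$, but none of them depends on $P$.

\begin{definition}\label{def:stuck}
Let $B\subseteq U(z)$ have size $s>s_0$, and put $\delta=s/(h\ell^3)$. We say that $B$ is \emph{stuck at} $z$ if
\begin{enumerate}
\item[(i)] $|H(B,\delta)|<2hs$, and
\item[(ii)] $\min\{|R(F)|,|N(F)|\}<hs$ for every nonempty $F\subseteq B$.
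\end{enumerate}
The set $P$ is \emph{good} if it has no state $(B,\alpha)$ of level above $s_0$ such that $B$ is stuck at $z(B,\alpha)$.
\end{definition}

\begin{lemma}\label{lem:good}
If $P$ is good, then the round finds the sink.
\end{lemma}

\begin{proof}
Put $\theta=1-1/(h\ell^3)$, and call a state $(B,\alpha)$ \emph{admissible} if $|B|\le g\,\theta^{|\alpha|}$. We show by induction on the level that the face of an admissible state is solved once that state has been processed. Since $(P,\emptyset)$ is admissible, this proves the lemma.

Levels up to $s_0$ are handled by the base rule. Let $(B,\alpha)$ be admissible of level $s>s_0$, and use the notation above for $z=z(B,\alpha)$. Since $g\,\theta^r\le ne^{-\ell}<1$, we have $|\alpha|<r$.

For each $i\in B$, the state $(B\setminus\{i\},\alpha)$ is admissible and has face $z[i\leftarrow0]$. So this facet is already solved. If $a_i=0$ for some $i\in B$, then $z$ is solved too, by Lemma~\ref{lem:basic}(a). We may therefore assume that $a_i=1$ for all $i\in B$. Then $w^i=\sigma(z[i\leftarrow0])$ is in the pool for all $i\in B$.

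It suffices to show that at least $hs$ indices $j$ have $w^j$ in the pool when the fixing rule is reached, since that rule then solves $z$. As $B$ is not stuck at $z$, there are two cases.

\emph{Case 1: $|H(B,\delta)|\ge2hs$.} At least $2hs-s\ge hs$ elements $j$ of $H(B,\delta)$ lie outside $B$. Fix one of them. It lies outside $P$, because $U(z)\cap P=B$. Let $\alpha'$ extend $\alpha$ by assigning $1-a_j$ to $j$, and let $B'=B\setminus D_j$. Then $|\alpha'|=|\alpha|+1\le r$ and $|B'|\le s-\delta=\theta s$. So $(B',\alpha')$ is an admissible state of lower level, and its face is solved.

This face is obtained from $z[j\leftarrow1-a_j]$ by assigning $0$ to the coordinates in $B\cap D_j$. On these coordinates $a$ is $1$, so $w^j$ is $0$. Hence the face contains $w^j$, and by Lemma~\ref{lem:basic}(a) its sink is $w^j$. Thus $w^j$ is in the pool.

\emph{Case 2: some nonempty $F\subseteq B$ has $|R(F)|\ge hs$ and $|N(F)|\ge hs$.} The guessing rule considers this $F$, with $R=R(F)$, and forms $\lfloor|R|/(hs)\rfloor\ge|R|/(2hs)$ blocks. Let $j\in N(F)$. The vertex $w^j$ differs from $\mu$ in at most $|R|/h$ places, so on some block $Q$ it differs from $\mu$ in at most $2s$ places.

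The rule therefore makes the call in which $\nu$ is the restriction of $w^j$ to $Q$ and $j$ is assigned $1-a_j$. The called face lies in $z[j\leftarrow1-a_j]$ and contains $w^j$. By Lemma~\ref{lem:basic}(a), this call adds $w^j$ to the pool.
\end{proof}

\subsection{Stuck Sets Are Rare}

A stuck set of size $s$ consists of a small fingerprint and a remainder. The next lemma places the remainder in a set of size $O(hs)$ that is determined by the fingerprint. For nonempty $F$, let $Y(F)$ be the smaller of $R(F)$ and $N(F)$, taking $R(F)$ in case of a tie. Let $Y(\emptyset)=\emptyset$.

\begin{lemma}\label{lem:finger}
Let $B$ be stuck at $z$, with $s$ and $\delta$ as in Definition~\ref{def:stuck}. Then there are a set $Z\subseteq B$ with $|Z|\le4s/\ell$ and sets $A,F\subseteq Z$ such that
\[
B\setminus Z\subseteq H(A,\delta)\cup Y(F)\qquad\text{and}\qquad |H(A,\delta)\cup Y(F)|\le3hs .
\]
\end{lemma}

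\begin{proof}
Call $i\in B$ \emph{heavy} if $|D_i\cap B|\ge2\ell\delta$, and \emph{light} otherwise. We use $A$ to cover the heavy elements and $F$ to cover the light ones.

Put each element of $B$ into $A$ independently with probability $1/\ell$. For heavy $i$, the variable $|D_i\cap A|$ has mean $m\ge2\delta$ and variance at most $m$. Since $s>s_0$, we have $\delta>\ell^2\ge2\ell$. Chebyshev's inequality gives
\[
\Pr\big[\,|D_i\cap A|<\delta\,\big]\le\frac4m\le\frac2\delta\le\frac1\ell .
\]
Let $A'$ be the set of heavy elements outside $H(A,\delta)$. The expectation of $|A|+|A'|$ is at most $2s/\ell$. Fix a choice of $A$ with $|A|+|A'|\le2s/\ell$.

If there is no light element, let $F=\emptyset$. Otherwise, start with $F$ consisting of one light element. As long as some light element lies outside $N(F)$, add one such element to $F$. Each addition removes more than a fraction $1/h$ of $R(F)$. After $\lceil h\ln n\rceil$ additions $R(F)$ would be empty, and then $N(F)=U(z)$. So the process stops with $|F|\le h\ln n+2\le h\ell$, and at that point all light elements lie in $N(F)$.

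Now let
\[
Z=A\cup A'\cup\bigcup_{i\in F}(D_i\cap B).
\]
This set contains $F$, because $i\in D_i$. As the elements of $F$ are light,
\[
|Z|\le\frac{2s}{\ell}+h\ell\cdot2\ell\delta=\frac{4s}{\ell}.
\]

Let $k\in B\setminus Z$. If $k$ is heavy, then $k\in H(A,\delta)$ since $k\notin A'$. If $k$ is light, then $F$ is nonempty and $k\in N(F)$. Moreover, $k$ lies in no $D_i$ with $i\in F$, so $w^i_k=a_k$ for all $i\in F$, and thus $k\in R(F)$. Hence $k\in Y(F)$.

Finally, $H(A,\delta)\subseteq H(B,\delta)$ has fewer than $2hs$ elements by (i), and $Y(F)$ has fewer than $hs$ elements by (ii).
\end{proof}

\begin{lemma}\label{lem:count}
For every face $z$ and every $s>s_0$, at most $(256h)^s$ sets of size $s$ are stuck at $z$.
\end{lemma}

\begin{proof}
We describe a triple $(Z,A,F)$ from Lemma~\ref{lem:finger} by a list of length $\lfloor4s/\ell\rfloor$. Each entry is either blank, or an element of $Z$ with two bits that record its membership of $A$ and $F$. So there are at most $(4n+1)^{4s/\ell}\le16^s$ triples.

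Given $z$, $s$ and the triple, $B\setminus Z$ is a subset of size at most $s$ of a known set of size at most $3hs$. This leaves at most $\sum_{t\le s}\binom{3hs}{t}\le(3eh)^s$ possibilities. The lemma follows since $16\cdot3e<256$.
\end{proof}

\subsection{A Round Is Likely to Succeed}

The face of a state $(B,\alpha)$ is determined by $P\setminus B$ and $\alpha$ alone. We can therefore choose the face first and count the possibilities for $B$ afterwards.

\begin{proof}[Proof of Proposition~\ref{prop:success}]
Suppose that $P$ is not good, as witnessed by a state $(B,\alpha)$ of level $s>s_0$. There are $\binom{n}{g-s}$ choices for $P\setminus B$ and, by \eqref{eq:alpha}, at most $2^{s_0}$ choices for $\alpha$. These determine the face. By Lemma~\ref{lem:count}, at most $(256h)^s$ choices remain for $B$, and then $P$ is determined. Since
\[
\binom{n}{g-s}\Big/\binom ng=\prod_{t=0}^{s-1}\frac{g-t}{n-g+t+1}\le\Big(\frac{2g}{n}\Big)^s\le(1024h)^{-s},
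\]
the probability that $P$ is not good is at most
\[
\sum_{s=s_0+1}^{g}2^{s_0}\,(256h)^s\,(1024h)^{-s}\le2^{s_0}\sum_{s>s_0}4^{-s}<2^{-s_0}\le\tfrac12 .
\]
The proposition now follows from Lemma~\ref{lem:good}.
\end{proof}

This also completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion and Further Research}

We have shown that the sink of an arbitrary unique sink orientation can be found in expected time $2^{O(n^{2/3}\log^3n)}$, and that the same bound holds for the number of arithmetic operations needed to solve \textsc{P-LCP}. We have not optimised the constants or the logarithmic factors, and the threshold $n_0$ is far too large for the algorithm to be practical.

The exponent $2/3$ comes from two competing requirements. The union bound needs $g=O(n/h)$, while \eqref{eq:large} needs $g\ge h^2$ up to logarithmic factors. Together they limit $h$ to about $n^{1/3}$, and the running time is $2^{\widetilde O(n/h)}$. The second requirement arises because Case~1 of Lemma~\ref{lem:good} may enlarge $\alpha$ about $h$ times. It would be interesting to find a rule that shrinks $\alpha$ again, as this might lead to the exponent $1/2$ of Random-Facet on acyclic orientations.

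Our algorithm stores a pool of superpolynomial size, and it relies on the random choice of $P$. We do not know whether the same running time is possible in polynomial space, or whether a deterministic algorithm can find the sink of every USO with $2^{o(n)}$ vertex evaluations.

\end{document}
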